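# ASEP(q,j) at small fixed asymmetry converges to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every spin $j$ and every fixed $q$ close enough to $1$, the height function of ASEP($q,j$) near density $j$ converges to the directed landscape under $1{:}2{:}3$ scaling. In particular, the current has Tracy–Widom fluctuations of order $T^{1/3}$.

## 1 Introduction

This paper concerns ASEP($q,j$), the exclusion process with up to $2j$ particles per site constructed in [CGRS]. Corwin, Shen and Tsai [CST] found a Gärtner transform for it, and deduced that its height function converges to the KPZ equation when $q\to1$ along with the scaling. That is an instance of weak KPZ universality. The strong universality conjecture predicts that at *fixed* $q$ the fluctuations have order $T^{1/3}$ and are governed by the KPZ fixed point [MQR] and the directed landscape [DOV]. We prove this for every $j$ and all $q$ in an interval $(q_0(j),1)$.

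Such limits are known for exactly solvable models, including TASEP [MQR, DV], ASEP [TW, ACH1, ACH2] and the KPZ equation [QS, Vir, Wu]. Without solvability, they are known in regimes where the model approaches a solvable one as the scale grows [QS, DZ, Ran]. The exponent $1/3$ is known for several fixed models with product invariant measures [BKS, LNS]. For ASEP($q,j$) with $j>1/2$, neither an exact solution nor a formula for the non-trivial translation invariant stationary measures is known, and these methods do not apply.

We show instead that the directed landscape is stable. By [CST] and [Wu], the model is close to it at one large scale. We prove that the distance contracts each time the scale is doubled, once three constants are readjusted. The main step is a Liouville theorem: the only first-order deformations of the directed landscape that can arise are changes of drift, height scale and time scale.

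Several ideas come from earlier work. Replacing thin time slabs one at a time, and localizing each replacement near the maximizers, is the strategy of Dauvergne and Zhang [DZ], who assume exact KPZ fixed point marginals. Deriving a contraction from compactness and a Liouville theorem follows Avellaneda and Lin [AL]. An approximate variational formula for ASEP appears in [ACH2], and our proof of one uses the label process of [BS].

### 1.1 Definition of the model and the main results

Write $q=e^{-\sqrt\varepsilon}$ and $[n]_q=(q^n-q^{-n})/(q-q^{-1})$.

**Definition 1.1.** Let $2j\in\mathbb N$. In ASEP($q,j$), site $x\in\mathbb Z$ holds $\eta(x)\in\{0,\dots,2j\}$ particles. If $(\eta(x),\eta(x+1))=(m,m')$, particles cross this bond to the right and to the left at the respective rates
$$\frac{q^{m-m'-2j-1}[m]_q[2j-m']_q}{2[2j]_q},\qquad \frac{q^{m-m'+2j+1}[2j-m]_q[m']_q}{2[2j]_q}.$$
The height function satisfies $h(x)-h(x-1)=\eta(x)-j$. A jump from $x$ to $x+1$ lowers $h(x)$ by one, and the reverse jump raises it by one.

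We couple all initial data as follows. Each bond has two Poisson clocks, of rates $r_0=[2j]_q/(2q)$ and $q^2r_0$. At each ring, draw independent $U,V\in\{1,\dots,2j\}$ with
$$\mathbf P(U\le m)=\mathbf P(2j+1-V\le m)=\frac{1-q^{2m}}{1-q^{4j}}.$$
The first clock moves a particle right if $\eta(x)\ge U$ and $\eta(x+1)<V$. The second moves a particle left if $\eta(x)<U$ and $\eta(x+1)\ge V$. Multiplying out gives the rates above.

Let $\mathfrak h(x,s;y,t)$ be the height at $(y,t)$ started at time $s$ from the wedge $w_x=-j|\cdot-x|$, interpolated linearly in $x$ and $y$. Write $L_{s,t}(x,y)$ for the directed landscape.

**Theorem 1.2.** For every $j$ there is $q_0<1$ with the following property. For each $q\in(q_0,1)$ there are $v,\chi,\xi>0$ such that, as $T\to\infty$,
$$\mathfrak h^T_{s,t}(x,y):=\frac{\mathfrak h(\xi T^{2/3}x,Ts;\xi T^{2/3}y,Tt)+vT(t-s)}{\chi T^{1/3}}\ \Rightarrow\ L_{s,t}(x,y).$$
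The convergence is joint for finitely many pairs $s<t$, and locally uniform in $(x,y)$. The Wasserstein distance from $\mathfrak h^T_{0,1}(0,0)$ to the GUE Tracy–Widom law is $O(T^{-1/400})$. As $q\to1$,
$$v=j^2\varepsilon^{1/2}+\Big(\frac{j^4}3+\frac{j^2}{12}+o(1)\Big)\varepsilon^{3/2},\qquad \chi^3\sim\frac{j^2\sqrt\varepsilon}4,\qquad \xi^3\sim4j\varepsilon .$$

**Theorem 1.3.** Let $q\in(q_0,1)$. Consider initial data whose rescalings $f^T(x)=h_0^T(\xi T^{2/3}x)/(\chi T^{1/3})$ are bounded above by $C(1+|x|)$ and converge to $f\not\equiv-\infty$ in the local hypograph topology. Then, jointly with Theorem 1.2 and in the same sense,
$$\frac{h_{Tt}(\xi T^{2/3}y)+vTt}{\chi T^{1/3}}\ \Rightarrow\ \sup_x\big(f(x)+L_{0,t}(x,y)\big),$$
which is the KPZ fixed point started from $f$.

### 1.2 Proof of Theorems 1.2 and 1.3

From now on, time is measured in units of $2(2j\varepsilon)^{-2}$ and space in units of $(j\varepsilon)^{-1}$. The Gärtner transform of [CST] is $Z=e^H$, where at microscopic time $t'$
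$$H=2\sqrt\varepsilon\,h+\big(\cosh(2j\sqrt\varepsilon)-1\big)t'.$$
We call $H$ a *profile* and $\int Z$ its *mass*. Let $A_{s,t}(x,\cdot)$ be the profile at time $t$ started at time $s$ from the *normalized wedge* $2\sqrt\varepsilon\,w_x-\log(2\sqrt\varepsilon)$, whose mass is of order one. We abbreviate $A_t=A_{0,t}$ and $L_t=L_{0,t}$.

Juxtaposition denotes max-plus composition. Thus $(GG')(x,y)=\sup_z(G(x,z)+G'(z,y))$, and $fG$, $Gg$ and the number $fGg$ are defined in the same way.

A *test* is a triple $(F,f,g)$, where $F:\mathbb R\to\mathbb R$ is 1-Lipschitz and $f,g:\mathbb R\to[-\infty,\infty)$ are upper semicontinuous with finite suprema. It has *size* $M\ge1$ if, for some $x_0$,
$$f(x)\le\sup f+1-|x-x_0|/M,\qquad g(x)\le\sup g+1-|x-x_0|/M.$$
Size *at scale $t$* refers to the space unit $t^{2/3}$ and the height unit $t^{1/3}$. Fix $p=400$ and $\kappa=1/100$. For a function $\Delta_t$ of tests, put
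$$\|\Delta\|_t=\sup_{M\ge1}\ \sup_{\text{size $M$ at scale $t$}}t^{-1/3}M^{-p}|\Delta_t(F,f,g)|.$$
When $\Delta_t=\mathbf EF(fK_tg)-\mathbf EF(fK'_tg)$, we call this $\operatorname{dist}_t(K,K')$.

For $\pi=(c,\alpha,\beta)$, define
$$L^\pi_{s,t}=c(t-s)+\alpha L_{\beta s,\beta t},\qquad e_n(\pi)=\sup_{1\le m\le n}(m/n)^\kappa\operatorname{dist}_m(A,L^\pi),$$
and $|\pi|_n=n^{2/3}|c|+|\alpha|+|\beta|$. Let $\pi_0=(-\frac1{12},1,1)$.

We also need a priori bounds. Given $c$, let $A^{(m)}(x,y)=m^{-1/3}\big(A_m(m^{2/3}x,m^{2/3}y)-cm\big)$. Let $\varphi_m(d)=d^2$ for $|d|\le m^{1/3}$, continued by its tangent lines. Let $X_m\ge0$ be the least number such that, for all $x,y$ and with $d=y-x$,
$$-1.01d^2+|d|-|x|-X_m\le A^{(m)}(x,y)\le-0.99\varphi_m(d)-|d|+|x|+X_m.\tag{1.1}$$
Fix $C_0$ such that $\mathbf P(|Y|>r-\frac12)\le C_0r^{-10}$ for $r\ge1$, both when $Y$ is Tracy–Widom and when $Y$ is the centered and scaled narrow wedge solution of the KPZ equation at any time $m\ge1$. This is possible by [CG1, CG2].

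**Proposition 1.4.** For each $k\ge20$ there are $B,D<\infty$ and $\zeta>0$ such that the following holds for $q$ near $1$, $|c|\le1$ and $n\ge1$. If
$$\mathbf P\big(|A^{(m)}(x,y)+(x-y)^2|>r\big)\le C_0r^{-10}+\zeta\qquad(1\le m\le n,\ \ |x|,|y|\le D,\ \ r\ge1),\tag{T}$$
then
$$\mathbf P(X_m>r)\le(B/r)^k\qquad(1\le m\le4n,\ \ r>0).\tag{S}$$

**Proposition 1.5.** For each $\lambda_0>0$ there is $n_0\ge\lambda_0^{-1/\kappa}$ such that $e_{n_0}(\pi_0)\le\lambda_0$ for all $q$ near $1$.

**Proposition 1.6.** There is $k$ such that, for each $B$, the following holds for some $\lambda_*>0$ and all $q$ near $1$. Suppose that $|c|\le1$, that $|\alpha-1|,|\beta-1|\le\lambda_*$, that (S) holds, and that $e_n(\pi)\le\lambda$ with $n^{-\kappa}\le\lambda\le\lambda_*$. Then some $\pi'$ satisfies
$$|\pi'-\pi|_n\le\sqrt\lambda,\qquad e_{2n}(\pi')\le2^{-\kappa/2}\lambda.$$
Moreover, $\operatorname{dist}_m(L^\pi,L^{\pi'})\le C|\pi-\pi'|_m$ for all $\pi,\pi'$ whose last two coordinates are near $1$.

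*Proof of Theorem 1.2.* Choose $k$, then $B,D,\zeta,\lambda_*$, then a small $\lambda_0$, then $n_0$, and finally $q_0$. Put $n_i=2^in_0$ and $\lambda_i=2^{-i\kappa/2}\lambda_0$. We use Proposition 1.6 to construct $\pi_i$ with $e_{n_i}(\pi_i)\le\lambda_i$.

Suppose $\pi_0,\dots,\pi_i$ have been constructed. Then $|\pi_i-\pi_l|_{n_l}\le C\sqrt{\lambda_l}$ for $l\le i$. We check (T) with $n=n_i$ and $c=c_i$. For $m\le n_0$ it follows from the convergence to the narrow wedge solution [CST, Theorem 1.4]. For $n_{l-1}<m\le n_l$, the variable in (T) is within Wasserstein distance $CD^p\sqrt{\lambda_0}$ of the Tracy–Widom law, which suffices when $\lambda_0$ is small. So (S) holds and the induction continues.

Hence $\pi_i\to\pi=(c,\alpha,\beta)$, (S) holds for all $m$, and
$$\operatorname{dist}_m(A,L^\pi)\le Cm^{-1/400}.$$
Define
$$v=\frac{\cosh(2j\sqrt\varepsilon)-1-2cj^2\varepsilon^2}{2\sqrt\varepsilon},\qquad \chi^3=\frac{\alpha^3\beta j^2\sqrt\varepsilon}4,\qquad\xi^3=4\beta^2j\varepsilon.$$
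The rate of convergence follows. So do the asymptotics, since $\lambda_0$ may be taken arbitrarily small as $q\to1$.

For finitely supported $f$, we now know that $f\mathfrak h^T_{s,t}$ converges to $fL_{s,t}$ in finite-dimensional distributions. Take a subsequential limit of $\mathfrak h^T$ on a countable dense set. It has independent increments, and it satisfies the reverse triangle inequality by Proposition 2.3(c) below. So it defines a monotone coupling of KPZ fixed points that has independent increments and commutes with height shifts. By [DZ, Theorem 1.3], every such coupling is given by the directed landscape.

For local uniformity, let $x',y'$ be the points of $\sigma^{2/3}\mathbb Z$ nearest to $x,y$. By (S) and Proposition 2.3(c),
$$\mathfrak h^T_{s+\sigma,t-\sigma}(x',y')-\sigma^{1/4}\le\mathfrak h^T_{s,t}(x,y)\le\mathfrak h^T_{s-\sigma,t+\sigma}(x',y')+\sigma^{1/4}$$
on any compact set, with probability tending to one as $T\to\infty$ and then $\sigma\to0$. Continuity of $L$ finishes the proof. ∎

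*Proof of Theorem 1.3.* With probability tending to one, only initial sites within distance $CT$ of the origin matter. There $h_0=\max_x(h_0(x)+w_x)$. By (2.1) below, the rescaled height is $f^T\mathfrak h^T_{0,t}+o(1)$, locally uniformly. By (S), the maximizers are tight. Now apply Theorem 1.2. ∎

### 1.3 Outline

Section 2 shows that $A$ is approximately max-plus linear and local, uniformly as $q\to1$. Section 3 proves Propositions 1.4 and 1.5. Section 4 collects facts about $L$. Sections 5 and 6 prove Proposition 1.6.

## 2 Microscopic variational formula

Given a parameter $N\ge2$, write $Y\prec1$, or $Y=O_\prec(1)$, if $\mathbf P(|Y|>N^\gamma)\le C_{\gamma,l}N^{-l}$ for all $\gamma,l>0$, uniformly for $q$ near $1$. Constants added to profiles are rounded so that the heights being compared differ by integers.

The coupling preserves the order of height functions. It also preserves the sitewise order of configurations, which we write $H\preceq H'$. It is invariant in law under $h(x)\mapsto h(-x)$. All three facts are read off from the update rule.

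**Lemma 2.1.**

(a) The kernels $A_t(x,y)$ and $A_t(y,x)$ have the same law.

(b) If $H_0\preceq H_0'$ and $Z''_0=Z_0\vee Z_0'$, then $\mathbf E\big[Z''_t(y)/(Z_t(y)+Z'_t(y))\big]\le1$.

*Proof.* We use fusion [Ku, Bu]. Split each site into $2j$ slots. Run ordinary ASEP with rates $r_0,q^2r_0$ between sites and $\Lambda r_0,\Lambda q^2r_0$ within sites, and let $\Lambda\to\infty$. Before each ring between sites, the slots of each site are then in their reversible law. For a sitewise ordered family of configurations, the last slot of site $x$ is occupied in exactly those with $\eta(x)\ge U$, and the first slot of site $x+1$ in exactly those with $\eta(x+1)\ge V$. So the limit is our coupling. It therefore suffices to treat ASEP with bond-dependent rates of constant ratio $q^2$.

For that process, (a) is color-position symmetry [BB].

For (b), the configuration $\eta''$ lies between $\eta$ and $\eta'$. Rank the particles of $\eta'-\eta$ by the value of $h'-h$, and mark those belonging to $\eta''$. Then $h''-h=\Theta(h'-h)$, where $\Theta$ is the height function of the marks. Initially $\Theta(r)=r^+$.

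Condition on the trajectories of $\eta$ and $\eta'$. The marks then perform ASEP on the ranks, a bond being open when the two particles are adjacent [BS]. On an open bond, the drift of $Y(r)=q^{-2\Theta(r)}$ is a positive multiple of
$$Y(r-1)+q^2Y(r+1)-(1+q^2)Y(r).$$
This expression vanishes on $1+q^{-2r}$, which dominates $Y$ initially. Hence the conditional mean of $Y(r)$ stays below $1+q^{-2r}$. Take $r=h'_t(y)-h_t(y)$. ∎

Let $H^1\preceq\dots\preceq H^m$ with $m\le N^C$, and let $H_0=\max_iH_0^i$. Apply (b) and Markov's inequality along a binary splitting of $\{1,\dots,m\}$. This gives, for each $t$ and $y$,
$$0\le H_t(y)-\max_iH^i_t(y)\prec1.\tag{2.1}$$

By [CST, Proposition 2.1], $Z$ solves a discrete stochastic heat equation. So the mass is a martingale, and $\mathbf EZ_t=P_tZ_0$ for the lattice heat semigroup $P_t$. In particular,
$$Z_0\ge Z_0'\quad\Longrightarrow\quad Z_t\ge Z'_t\ \text{ and }\ \mathbf E(Z_t-Z_t')=P_t(Z_0-Z_0').\tag{2.2}$$

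**Lemma 2.2.** Fix $t_0$. If the initial mass is at most $e^N$, then
$$\sup\big\{|H_t(x)-\log P_tZ_0(x)|:\ t\le t_0,\ |x|\le N,\ P_tZ_0(x)\ge e^{-N}\big\}\prec1.$$

*Proof.* We first prove a relative moment bound, working in lattice units. Each atom at time $s$ of a random walk bridge of duration $t$ is at most $C(s\wedge(t-s))^{-1/2}$, whatever the endpoints. Indeed, the bridge makes at least $t/4$ jumps outside probability $Ce^{-ct}$, and given the numbers of up and down jumps its position is a difference of independent binomials.

The weights $p_{t-s}(x-y)P_sZ_0(y)/P_tZ_0(x)$ are a mixture of such laws. So the Burkholder estimate [CST, Lemma 3.1] shows that $\Gamma(t)=\sup_x\|Z_t(x)/P_tZ_0(x)-1\|_{2l}^2$ satisfies
$$\Gamma(t)\le C\varepsilon\int_0^t(1+\Gamma(s))\big(s^{-1/2}+(t+1-s)^{-1/2}\big)ds\qquad(t\ge1).$$
Thus $\Gamma(t)\le C\varepsilon\sqrt t$ for $1\le t\le C\varepsilon^{-2}$.

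Return to our units, and set $U_s(t,x)=\log P_{t-s}Z_s(x)$. The Markov property and Minkowski's inequality give
$$\|e^{U_{s'}-U_s}-1\|_{2l}\le C_l(s'-s)^{1/4}\qquad(\varepsilon^{7/4}\le s'-s\le1).\tag{2.3}$$

We pass from $U_0$ to $U_t=H_t$ in short steps, as in [Mu]. First use steps of a dyadic length $\sigma\approx N^{-\gamma}\vee\varepsilon^{7/4}$. Then use the times $s_i$, where $s_i$ is the largest multiple of $2^{-i}$ not exceeding $(t-2^{-i})^+$. Stop when $2^{-i}\approx\varepsilon^{7/4}$. The final interval costs $O_\prec(1)$, since each bond rings $O(\varepsilon^{-1/4})$ times in mean and a ring changes $H$ by at most $2\sqrt\varepsilon$.

By Doob's inequality, we may assume that the mass stays below $e^{2N}$. Heat kernel bounds then show that $U_s$ is $(N/(t-s))^C$-Lipschitz in $(t,x)$ wherever $U_s\ge-3N$. For steps of length about $2^{-i}$, it therefore suffices to use (2.3) on a grid of $(N2^i)^C$ points. Outside probability $O(N^{-l})$, for any $l$, each such step changes $U$ by at most $C2^{-i/8}$ as long as $U\ge-2N$. The total change is $O(N^\gamma)$, so that condition persists along the chain. ∎

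**Proposition 2.3.** Let $1\le t\le N$.

(a) For a large constant $C$, the largest oscillation of $A_t$ on a square of side $N^{-C}$ in $[-N,N]^2$ is $O_\prec(1)$. Uniformly on $[-N,N]^2$,
$$-C(x-y)^2-t\,O_\prec(1)\le A_t(x,y)\le Ct-5|x-y|+O_\prec(1).$$

(b) Let $I=[-N^5,N^5]$. Suppose that $|H_0|\le N^{20}$ on $I$, that $H_0\ge-N^3$ on $[-N,N]$, and that the mass outside $I$ is at most $e^{-N^4}$. Suppose also that $H_0$ oscillates by at most $\omega$ on subintervals of $I$ of length $N^{-C}$. Then, uniformly in $|y|\le N$,
$$\big|H_t(y)-\sup_{z\in I}(H_0(z)+A_t(z,y))\big|\le C\omega+O_\prec(1).$$

(c) If $s-r$ and $u-s$ lie in $[1,N]$, then $\sup_{[-N,N]^2}|A_{r,u}-A_{r,s}A_{s,u}|\prec1$.

*Proof.* (a) Fix $x$. Applying Lemma 2.2 over successive time steps of length in $[1,2]$ gives the lower bound. The last step shows that $A_t(x,\cdot)$ is within $O_\prec(1)$ of an $N^C$-Lipschitz function. By Lemma 2.1(a), the same holds in the other variable.

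This controls the oscillation along the lines of a grid of mesh $N^{-C}$. For $x<x'$, the difference $A_t(x',y)-A_t(x,y)$ increases in $y$. So the oscillation in a grid square is at most a constant times the oscillation on its boundary. The upper bound follows from $\mathbf Ee^{A_t(x,y)}\le e^{Ct-5|x-y|}$ at grid points.

(b) As in (a), $H_t\ge-2N^3$ on $[-N,N]$ outside negligible probability, and it suffices to treat $y$ in a grid. By (2.2), we may replace $H_0$ by the smallest profile that agrees with it on $I$. This profile is a maximum of wedges. If $\varepsilon^{-1}\le N^{C'}$, with $C'$ a large constant, apply (2.1) to all these wedges and note that $\log\varepsilon\prec1$.

Otherwise, let $H_0'$ be the maximum, over $z$ in an $N^{-C}$-grid of $I$, of $H_0(z)$ plus the normalized wedge at $z$. Let $I'=[-N^{30},N^{30}]$. By the local limit theorem, both $\log P_1Z_0$ and $\log P_1Z_0'$ equal
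$$\sup_{z\in I}\big(H_0(z)-(\,\cdot-z)^2\big)+O(\omega+\log N)$$
on $I'$. By Lemma 2.2, $|H_1-H_1'|\le C\omega+O_\prec(1)$ there. The masses outside $I'$ have mean at most $e^{-N^{25}}$. Monotonicity and (2.2) therefore carry the bound to time $t$. Now apply (2.1) to $H'$, and use (a).

(c) Apply (b) to $H_0=A_{r,s}(x,\cdot)$, with $x$ in a grid. By (a), this extends to all $x$, and points $z\notin I$ do not contribute to the composition. ∎

**Lemma 2.4.** Assume (S) for durations up to $m$, and let $\ell=m^{0.7}$. Let $\tilde A$ be built from a second family of clocks that agrees with the first on $[x-\ell,x+\ell]$. For $|y-x|\le\ell/10$ and $\gamma>0$,
$$\mathbf P\big(|\tilde A_m(x,y)-A_m(x,y)|>m^\gamma\big)\le Cm^{1-k/100}.$$

*Proof.* Let $x_\pm=x\pm\ell$ and $E=\ell^2/m=m^{0.4}$. Start $H$ from the maximum of three normalized wedges: one at $x$, and two at $x_\pm$ lowered by $E/2$. Use the first family of clocks.

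Apply (S), centered at $x$ and at $x_\pm$, with $r=m^{1/100}$ at all integer times. Interpolate between these times with Lemma 2.2. For the upper bound, first raise the profile to $-m^3$ near $x_\pm$ wherever it is lower. We obtain, for all $t\le m$,
$$\tilde A_t(x,x_\pm)-ct\le-0.7E,\qquad H_t(x_\pm)-ct\ge-0.6E.$$
The clocks agree between $x_-$ and $x_+$, so monotonicity gives $\tilde A_m(x,y)\le H_m(y)$.

By (S), $A_m(x,y)>A_m(x_\pm,y)-E/2$. Thus (2.1) gives $H_m(y)\le A_m(x,y)+m^\gamma$. Exchange the roles of the two families to conclude. ∎

## 3 A priori bounds, proof of Propositions 1.4 and 1.5

*Proof of Proposition 1.4.* Let $Q$ be a large integer. For $m\le Q$, Lemma 2.2, Proposition 2.3(a) and the Gaussian lower bound on $P_m$ show that all moments of $X_m$ are bounded, uniformly in $q$. We show that the bound in (S) for $m/Q$ implies it for $m$, when $Q\le m\le n/2$.

Work at scale $m$, and split $[0,1]$ into $Q$ equal pieces with kernels $G_i$. Let $Y_i\ge0$ be the least number such that
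$$-1.01Qd^2+10|d|-\frac{|x|}{4Q}-Y_i\le G_i(x,y)\le-0.99\frac{\varphi_m(Qd)}Q-10|d|+\frac{|x|}{4Q}+Y_i .$$
Apply (1.1) at scale $m/Q$, around centers spaced $rQ^{-1/3}/2$ apart. A union bound gives
$$\mathbf P(Y_i>r)\le CQ^2\big(3B/(Q^{1/3}r)\big)^k.\tag{3.1}$$
By Proposition 2.3(c), composing the pieces produces an error of at most $Y_0+(|x|+|d|)/4$. The moments of $Y_0$ are bounded in terms of $Q$.

Use convexity for the upper bound and a straight path for the lower bound. This shows that (1.1) holds at $(x,y)$ with $X_m$ replaced by
$$\textstyle\sum_{i=0}^QY_i-(|x|+|d|)/2.\tag{3.2}$$
Since $Y_1,\dots,Y_Q$ are independent,
$$\mathbf P\big(\textstyle\sum_iY_i>r\big)\le\mathbf P(Y_0>r/3)+Q\,\mathbf P(Y_1>r/3)+Q^2\,\mathbf P(Y_1>r/3Q)^2.$$
For large $Q$ and $B$, this is at most $(B/r)^k$ when $r\ge\Lambda B$, where $\Lambda$ depends only on $Q$ and $k$.

Now let $B\le r\le\Lambda B$. Outside probability $\Lambda^{-k}/4$, (3.2) is negative unless $|x|+|d|\le4\Lambda B$. In that region, let $x',y'$ be the integers nearest to $x,y$. Bound $A^{(m)}(x,y)$ from below by passing through $(x',1/Q)$ and $(y',1-1/Q)$. Bound it from above by extending the path to $(x',-1/Q)$ and $(y',1+1/Q)$.

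Take $D=10\Lambda B$. By (T), the two long kernels differ from their parabolas by at most $B/4+(|x'|+|y'|)/10$ at all these integer pairs, outside probability $CB^{-8}+CD^2\zeta$. This is below $\Lambda^{-k}/4$ if $B$ is large and then $\zeta$ is small.

On the remaining event, $X_m$ is at most $B/2$, plus a composition error, plus four variables distributed as $Y_1$. By (3.1), this exceeds $r$ with probability at most $\frac12(B/r)^k$. This completes the induction. For $n/2<m\le4n$, use (3.2) and enlarge $B$. ∎

*Proof of Proposition 1.5.* For any fixed $n_0$ and $q$ near $1$, (T) holds with $c=-1/12$ by [CST, Theorem 1.4]. So (S) holds, and a test of size $M$ contributes at most $CM^{2-p}$ to $\operatorname{dist}_m(A,L^{\pi_0})$. It therefore suffices to find $m_1$ such that this distance is at most $\lambda_0$ on every bounded range of $m\ge m_1$, once $q$ is near $1$. We then take $n_0\gg m_1$.

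By (S), we need only consider $f,g$ supported in a fixed window at scale $m$. Let $f_1(z)=\sup_x(f(x)-(x-z)^2)$. Take $N=m$ in Lemma 2.2 and Proposition 2.3. For $q$ near $1$,
$$fA_mg=\sup(H_{m-1}+g)+O_\prec(1),$$
where $H_0$ is a lattice approximation of $f_1$.

These initial data are near equilibrium, uniformly in $f$. By [CST, Theorem 1.3], $H$ converges as $q\to1$ to the solution $\log\int e^{f_1(z)+\mathcal H(z,\cdot)}dz$ of the KPZ equation, where $\mathcal H$ is the KPZ sheet at time $m-1$. By [Wu], the centered and rescaled sheet converges locally uniformly in law to $L_1$ as $m\to\infty$.

A first moment bound restricts the integral to a slightly larger window. Since $f_1\ge f(x)-1$ on $[x-1,x+1]$, the logarithm of the integral is then $f\mathcal H+o(m^{1/3})$ in probability, uniformly in $f$. This proves the claim. ∎

## 4 Estimates on the directed landscape

Brownian motions and bridges have variance 2 unless stated otherwise. We use the following facts.

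**(L1)** [DOV] The landscape has independent increments, and $L_{r,s}L_{s,t}=L_{r,t}$. It is invariant under translations, reflection, exchange of endpoints and $1{:}2{:}3$ scaling. The field $L_1(x,y)+(x-y)^2$ is stationary, and its maximal absolute value on a unit square has stretched exponential tails.

**(L2)** Given $m$ intervals $I_i$ at mutual distance at least $R$, one can couple $L_1$ with independent copies $L_1^{(i)}$ so that $L_1^{(i)}=L_1$ on $I_i^2$, outside probability $Cme^{-R^c}$. This comes from geodesic localization in exponential last passage percolation; see the proof of [HP, Lemma 3.2].

**(L3)** Let $\mu$ be the measure under which $h(0)$ has Lebesgue measure and $h-h(0)$ is a two-sided Brownian motion. If $h$ has measure $\mu$ and $h'=hL_1$, then $(h,h')$ and $(-h',-h)$ have the same measure. This is the limit, by [MQR], of time reversal for stationary TASEP.

**(L4)** [DOV, SV] For any $x_0$, the function $L_1(x_0,\cdot)$ is the top line of a shifted parabolic Airy line ensemble $\mathcal A$. For fixed $a$, and for $x>x_0$ and $y\ge a$,
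$$L_1(x,y)=\max_l\big(G_l(x)+\mathcal A[(a,l)\to(y,1)]\big).$$
The bracket is a last passage value, and $G_l(x)$ is measurable with respect to $\mathcal A|_{(-\infty,a]}$. Almost surely, finitely many $l$ suffice on each compact set. The mirror statement for $x<x_0$ holds with the same ensemble [DV].

In particular, if $f$ has compact support to the right of $x_0$, then
$$fL_1(y)-\mathcal A_1(y)=\max\Big\{fL_1(a)-\mathcal A_1(a),\ \max_{a\le z\le y}\big(b(z)-\mathcal A_1(z)\big)\Big\}.\tag{4.1}$$
The *barrier* $b(z)$ is the passage value to $(z,2)$. It depends only on $\mathcal A|_{(-\infty,a]}$ and on $\mathcal A_2,\mathcal A_3,\dots$ on $[a,z]$. The difference $b-\mathcal A_2$ is nondecreasing.

**(L5)** The ensemble has the strong Brownian Gibbs property, and a bridge conditioned to stay above a curve dominates a free bridge [CH]. By [Da], for any unit interval there is an ensemble whose top two lines are conditionally independent free bridges on that interval, and which becomes $\mathcal A$ when conditioned on an event of probability at least $c>0$. Also by [Da], the increments of these two lines on a unit interval at $x_0$ have bounded density with respect to Wiener measure.

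**(L6)** For finitely many points $x_i,y_l$, the probability $\mathbf P(L_t(x_i,y_l)\le u_i+u'_l\ \text{for all }i,l)$ is smooth in $(t,u,u')$. This follows from the Fredholm determinant formula for finitely many narrow wedges [MQR, QR].

**Lemma 4.1.** If $(f,g)$ has size $R$ and $R$ is large, then for all $r$,
$$\mathbf P(fL_1g\ge r+R^{-20})\ge0.9\,\mathbf P(fL_1g\ge r)-Ce^{-R^c}.$$

*Proof.* Write $fL_1g=\sup(h+\tilde h)$, where $h=fL_{0,1/2}$ and $\tilde h=L_{1/2,1}g$. By (L1), we may restrict all three spatial variables to a window of radius $R^4$.

Apply (4.1) to each half, with $x_0$ to the left of the window. Then $h+\tilde h$ is adapted to the two top lines, read from left to right, and its increments dominate those of their sum. Condition on the lower lines, and on the top lines beyond a point one unit to the right of the window. Stop at the first point where $h+\tilde h\ge r$.

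By (L5), the continuations dominate free bridges. Outside the allowed probability, their slopes are at least $-R^9$. Their sum rises by $R^{-20}$ within distance $R^{-30}$ with probability at least $0.9$. ∎

**Lemma 4.2.** If $f_i\to f$ in the hypograph topology, and the $f_i$ have bounded size about a common center, then $f_iL_t\to fL_t$ in total variation on each compact interval.

*Proof.* By (L1), we may assume that $t=1$ and that the supports lie in a fixed compact set. Apply (L4), with $x_0$ to the left of that set and $a$ strictly to the left of the interval. Keep only the top $m$ lines. This changes nothing outside an event whose probability tends to zero as $m\to\infty$, uniformly in $i$.

Condition on $\mathcal A|_{(-\infty,a]}$. The boundary data $\sup_x(f_i(x)+G_l(x))$, $l\le m$, are now deterministic, and we may take them to be nonincreasing in $l$. Every subsequence has a further subsequence along which they converge. We discard the lines whose data tend to $-\infty$.

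Suppose first that the lines are independent Brownian motions. The vector of passage values at $a+\sigma$ then has a density that is continuous in the boundary data [Wa], so it converges in total variation. Our conditional law is absolutely continuous with respect to Wiener measure. Its density can be approximated in $L^1$ by bounded functions of the increments after $a+\sigma$, with $\sigma$ small. So convergence in total variation holds under our law too. The limit is identified by the pathwise convergence $f_iL_1\to fL_1$. ∎

## 5 Localizing the error

Let $K$ be one of two flows.

- The flow $n^{-1/3}\big(A_{ns,nt}(n^{2/3}\cdot,n^{2/3}\cdot)-cn(t-s)\big)$, with (S) in force. We allow a further dilation of space and height by factors near $1$.
- The flow $L^\pi$, with $\pi$ near $(0,1,1)$.

Put
$$\Delta_t(F,f,g)=\mathbf EF(fK_tg)-\mathbf EF(fL_tg).$$
We call $K$ *$(n,\lambda)$-admissible* if $\lambda\ge n^{-\kappa}$ and $\|\Delta\|_t\le\lambda t^{-\kappa}$ for $1/n\le t\le1$. Viewed at scale $t\le1$, it is then $(tn,\lambda t^{-\kappa})$-admissible. Every error estimate in this section must be proportional to $\lambda$.

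We let $\theta>0$ be a small absolute constant, and we choose $k$ last. *With high probability* means outside probability $M^{-l}$ (or $\delta^l$), where $l$ can be made as large as needed by increasing $k$. We compose at most $Cn^{1/20}$ kernels at a time. By Proposition 2.3(c), such a composition is exact up to $O(n^{-1/4})$ in mean, and we suppress these errors when they are harmless.

Let $a_-=0.98$ and $a_+=1.02$. Given a window radius $W$, call a kernel $G$ of duration $t$ *$E$-tame* if
$$-a_+d^2/t-Et^{1/3}(1+|x|/W)\le G(x,y)\le-a_-t\varphi_n(d/t)+Et^{1/3}(1+|x|/W).$$
By (S) and a union bound,
$$\mathbf P(K_t\text{ is not $E$-tame})\le CWt^{-2/3}E^{-k},\tag{5.1}$$
and the same holds for $L$. The windows below are small enough that $\varphi_n$ is quadratic on them.

Tameness bounds the slopes of optimal paths. Let $J'\subset J$ be time intervals with $|J'|=|J|/2$, and let $v',v$ be the mean velocities of an optimal path on them. Suppose that the kernels of $J$, of $J'$ and of the components of $J\setminus J'$ are $E$-tame. Comparing the upper and lower bounds gives
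$$(v'-v)^2\le(a_+/a_--1)v^2+CE|J|^{-2/3}.$$
So the normalized displacement $u_J=|v|\,|J|^{1/3}$ satisfies
$$u_{J'}\le0.96\,u_J+C\sqrt E.\tag{5.2}$$

Fix a test, a duration $t$, a margin $R$ and a level $r\in[-\infty,\infty)$ such that $F$ is constant below $r$. Define
$$\operatorname{top}=\sup_{x,y}\big(f(x)+g(y)-a_+(x-y)^2/t\big),\qquad r_*=r\vee(\operatorname{top}-R).$$
Call a pair $(x,y)$ *active* if $f(x)+g(y)-a_-(x-y)^2/t\ge r_*-R$.

**Lemma 5.1.** Let $t\in[\frac12,2]$, $C\le M\le n^{1/100}$ and $M^{\theta/2}\le R\le M$. Let the test have size $M$, with $x_0=0$. Let $I_i\subset[-M^5,M^5]$ be closed intervals at mutual distance at least $R^3$. Suppose that every active pair lies in some $I_i^2$ and has $|x-y|\le R^2$. Then
$$\Delta_t(F,f,g)=\sum_i\mathbf E\,\Delta_t\big(F(\,\cdot\vee r_*\vee Y_i),f_i,g_i\big)+O(\lambda M^{-10}).$$
Here $f_i,g_i$ are the restrictions to $I_i$, and $Y_i$ is the maximum of independent copies of $f_lK_tg_l$ for $l<i$ and of $f_lL_tg_l$ for $l>i$.

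*Proof.* Bisect $[0,t]$ repeatedly, down to *bottom* intervals of length about $n^{-1/20}$.

Let $K^{(0)}=K$. Let $K^{(i)}$ use the same clocks within distance $R^3/3$ of $I_i$, and fresh clocks elsewhere. The flows $K^{(i)}$, $i\ge1$, are independent. By Lemma 2.4 and Proposition 2.3(a), the bottom kernels of $K^{(i)}$ and $K$ differ by at most $n^{-0.33}$ when $x$ is within $R^3/4$ of $I_i$ and $|x-y|\le n^{-1/200}$. This fails with probability at most $n^{-l}$, with $l$ as large as needed. For $L$, or for $L^\pi$, build such copies from (L2), independently on each bottom interval.

For a family of kernels $G=(G^{(i)})_{i\ge0}$, set
$$\Psi(G)=F(fG^{(0)}g)-F\big(r_*\vee\max_if_iG^{(i)}g_i\big).$$
Let $G_u$ use the copies of $K$ on $[0,u]$ and independent copies of $L$ on $[u,t]$. For $J=[u,u']$, put $\nabla_J=\Psi(G_{u'})-\Psi(G_u)$. Replacing the independent copies one at a time shows that the error in the lemma is $\mathbf E\nabla_{[0,t]}$.

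Call a dyadic interval $J$ *good* if its kernels are $R|J|^{-1/10}/100$-tame, with $W=2M^5$. Let $O_J$ be the event that all dyadic intervals outside $J$ are good. Writing $\hat J$ for the parent of $J$, we have
$$\nabla_{[0,t]}=\sum_{J\ne[0,t]}\nabla_J\mathbf 1_{O_{\hat J}\setminus O_J}+\sum_{J\text{ bottom}}\nabla_J\mathbf 1_{O_J}.\tag{5.3}$$

In the first sum, the event depends only on the noise outside $J$. Conditionally on that noise, the mean of $\nabla_J$ is a sum of at most $M^6$ values of $\Delta_{|J|}$. By (S), the sizes of the tests involved have $2p$-th moments at most $(M/|J|)^{Cp}$. Admissibility, (5.1) and the Cauchy–Schwarz inequality bound the mean of the first sum by
$$\lambda\sum_J(M/|J|)^{Cp}\big(R|J|^{-1/10}/C\big)^{-k/2}+O(n^{-1/5}).$$
For large $k$ this is $O(\lambda M^{-10})$.

In the second sum, we may assume that $J$ is good and that the bottom couplings succeed. Then $fG^{(0)}g\ge\operatorname{top}-R$, and only active pairs can give a value above $r_*$. For an active pair in $I_i^2$, iterate (5.2). The optimal paths for $G^{(0)}$ and $G^{(i)}$ stay within $CR^2$ of $I_i$, and they move less than $n^{-1/200}$ in each bottom interval. So their values agree up to $O(n^{-1/4})$, and $\Psi=O(n^{-1/4})$. The second sum therefore has mean $O(n^{-1/5})$, which is $O(\lambda M^{-10})$. ∎

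**Lemma 5.2.** Let $t\in[1,2]$, and let the test have size $M$. Let $\delta\le M^{-100}$ be small, suppose that $\lambda\le\delta^3$, and put $R=\delta^{-\theta}$.

Split $[0,t]$ into a *slab* of length $\delta$ and at most three other intervals, each carrying an independent copy of $K$ or of $L$. Suppose that one of these intervals is adjacent to the slab and has length at least $\frac14$. Let $h$ be $f$ composed with the kernels before the slab, and let $\tilde h$ be $g$ composed with the kernels after it.

With high probability, the following hold at scale $\delta$, with $r=-\infty$:

- $(h,\tilde h)$ has size $1/\delta$;
- all active pairs have $|x-y|\le R$;
- their first coordinates are covered by $R^5$ intervals of length $R^{50}$.

Moreover,
$$\mathbf E|\Delta_\delta(F,h,\tilde h)|\le C\lambda\delta^{1/4}.\tag{5.4}$$

*Proof.* By symmetry, suppose that the long interval precedes the slab. Call its last part, of length $\sigma=R^{75}\delta$, the *layer*. Choose chains of intervals with successively halved lengths, leading from $[0,t]$ to the slab and to the layer. The first ratio may exceed $\frac12$, which costs a constant in (5.2). With high probability, all the pieces involved are $R$-tame, with $W=1/\delta$. This gives the bound on the size.

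Fix an active pair $(x,y)$. At scale $\delta$, give the slab the kernel $-a_+d^2$, except at $(x,y)$, where it takes the value $-a_-d^2+2R$. Then $(x,y)$ lies on an optimal path. At scale one, the total displacement of this path is at most $CM^3R$. Since $0.96<2^{-1/20}$, (5.2) shows that its normalized displacements across the slab and across the layer are at most $R$.

Divide space into cells $I$ of length $\sigma^{2/3}$, which is $R^{50}$ at scale $\delta$. Let $h_-$ be the profile before the layer, and let $G$ be the kernel of the layer. Let $\hat h(x)$ be the supremum of $\tilde h$ within distance $R\delta^{2/3}$ of $x$. Put
$$V_I=(h_-|_{I^+})\,G\,(\hat h|_I),$$
where $I^+$ is the $R\sigma^{2/3}$-neighborhood of $I$.

At scale $\delta$, every $V_I$ is at most $\operatorname{top}+a_+R^2$. If $I$ contains an active point, then $V_I\ge\operatorname{top}-2R$. So at scale $\sigma$, every such cell has $V_I$ within $2R^{-23}$ of the maximum.

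Condition on $h_-$ and $\tilde h$. At most $1/\delta$ cells are relevant. Split them into $2R^3$ residue classes. The coupling in the proof of Lemma 5.1, used at scale $\sigma$, lets us take the $V_I$ in each class to be independent.

Fix a class, and let $\Lambda(r)=\sum_I\mathbf P(V_I\ge r)$, at scale $\sigma$. By admissibility, each $V_I$ is within Wasserstein distance $\lambda\sigma^{-\kappa}(2R)^p\le\delta^{2.9}$ of its counterpart for $L$. Lemma 4.1 therefore gives
$$\Lambda(r+R^{-21})\ge0.9\Lambda(r)-1.$$
We may assume that the class has more than $R$ cells. Let $r_1=\sup\{r:\Lambda(r)\ge\sqrt R\}$. Then $\Lambda(r_1)\ge\sqrt R$ and $\Lambda(r_1-R^{-21})\le2\sqrt R$. With high probability, the maximum is at least $r_1$, and at most $R$ values exceed $r_1-R^{-21}$. This proves the covering statement.

Merge nearby cells into at most $R^5$ intervals of length at most $R^{56}$, and apply Lemma 5.1 at scale $\delta$. This gives
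$$|\Delta_\delta(F,h,\tilde h)|\le C\lambda\delta^{1/3-\kappa}R^{5+56p},$$
which is at most $C\lambda\delta^{1/4}$ for small $\theta$. On the exceptional event, use admissibility and the moments of the size. ∎

## 6 Identifying the linearization, proof of Proposition 1.6

### 6.1 Compactness

Consider a sequence of $(n_i,\lambda_i)$-admissible flows with $\lambda_i\to0$. Write $D^i=\Delta^i/\lambda_i$.

**Lemma 6.1.** Along a subsequence, there is $D$ such that $\sup_{t_0\le t\le2}\|D^i-D\|_t\to0$ for every $t_0>0$. On tests of bounded size, $D$ is continuous under locally uniform convergence of $F$ and hypograph convergence of $f$ and $g$.

*Proof.* By rescaling, we may take $t\in[1,2]$. Consider a test of large size $M$. If $\lambda_i\le M^{-300}/8$, replace $K$ by $L$ one slab at a time, with $\delta\approx M^{-100}$. Then (5.4) gives $|\Delta^i_t|\le C\lambda_iM^{75}$. Otherwise (S) gives $|\Delta^i_t|\le CM^2\le C\lambda_iM^{302}$. Since $p=400$, tests of large size contribute uniformly little to the norm.

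Up to lattice translations and additive constants, tests of bounded size form a compact set. So it suffices to prove asymptotic equicontinuity. Let $(t_i,F_i,f_i,g_i)\to(t,F,f,g)$. Fix a small $\tau$, and put $u=t-2\tau$ and $\tau_i=(t_i-u)/2$. Replace the two end slabs using (5.4). This gives
$$D^i_{t_i}(F_i,f_i,g_i)=\mathbf E\,D^i_u(F_i,f_iL_{\tau_i},L'_{\tau_i}g_i)+O(\tau^{1/4}),$$
where $L'$ is an independent landscape.

Apply Lemma 5.1 with one large interval. Up to an arbitrarily small error, only the restrictions of the two profiles to a compact window matter, and only the restriction of $F_i'$ to a bounded interval.

Write $f_iL_{\tau_i}=(f_iL_{\tau_i-\tau/2})L_{\tau_i-\tau/2,\tau_i}$, and likewise for $g_i$. By Lemma 4.2, the restricted profiles converge in total variation. So we may replace them by $fL_\tau$ and $L'_\tau g$. Lemma 4.2, applied to small constant shifts of $f$, also lets us mollify $F_i$. The mollified functions converge in Lipschitz norm on bounded intervals. Hence two sequences with the same limit give asymptotically equal values. ∎

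Let $\mathcal D$ be the linear span of all such limits. Every $D\in\mathcal D$ is linear in $F$ and satisfies $\|D\|_t\le Ct^{-\kappa}$. It is invariant under translations, reflection and height shifts. For any partition of $[0,t]$,
$$D_t(F,f,g)=\sum_l\mathbf E\,D_{t_l-t_{l-1}}(F,fL_{0,t_{l-1}},L_{t_l,t}g).\tag{6.1}$$
To see this, pass to the limit in the slab-by-slab replacement. The profile $fK_s$ converges in hypograph law to $fL_s$, since $fK_sg$ converges in law for every $g$. Uniform integrability comes from (S). Lemma 5.1 and (5.4) also pass to the limit.

### 6.2 The Liouville theorem

**Proposition 6.2.** The space $\mathcal D$ has dimension at most three.

*Proof.* For each large $T$ we impose three linear conditions on $D$. We show that they force $D_t(F,f_0,g_0)=o(1)$ as $T\to\infty$, for any fixed $t$, $F$ and finitely supported $f_0,g_0$. The bound is uniform on bounded subsets of a finite-dimensional subspace of $\mathcal D$.

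This suffices. Given four elements of $\mathcal D$, choose for each $T$ a unit linear combination satisfying the conditions. Any limit of these combinations vanishes on a dense set of tests, so it is zero.

Put
$$\delta=T^{-3/2},\qquad\tau=T^{-1/1000},\qquad R=\delta^{-\theta}/3,\qquad\ell=R^{60},\qquad\rho_0=T^{0.99}.$$
In (6.1), use two end intervals with lengths in $[\tau,2\tau]$, and slabs of length $\delta$ between them. By (5.4), the ends contribute $O(\tau^{1/4})$.

Fix a slab and work at scale $\delta$. Let $h$ and $g$ be the independent profiles before and after the slab. Let $h'=hL_1$, using a fresh landscape.

By Lemma 6.1, the slab functional is weak-$*$ continuous in $F'$ on bounded sets. So it has the form $\int F'(r)\psi(r;h,g)\,dr$, with $\int|\psi|\,dr\le CT^{0.015}M^p$ for profiles of size $M$. There are $O(T^{3/2})$ slabs, and the height unit is $T^{-1/2}$. It therefore suffices to prove
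$$\int|\mathbf E\,\psi(r;h,g)|\,dr\le CT^{-1.1}.\tag{6.2}$$

We write $\lesssim$ for inequality up to a factor $T^{0.015}R^C$, and take $\theta$ so small that this factor is below $T^{0.02}$. *Negligible* means smaller than every power of $1/T$.

Outside a negligible event, the following hold by (L1) and (L5).

- Only the window $|x|\le RT$ matters.
- On twice that window, the top two Airy lines attached to each point of the supports have increments at most $(1+\sqrt z)\log T$ over distances $z\le10\rho_0$. The same then holds for $h$ and $g$.
- There $|h'-h|\le R/10$, and the maximizer defining $h'(y)$ lies within $R/10$ of $y$.

We call these the *regularity bounds*.

**Step 1: reduction to a local observable.** Given $r$, mark each integer $z$ with $(h+g)(z)\ge r-2R$. Group together successive marks at distance at most $2R^3$. A *cluster* is the convex hull of a group, enlarged by $R^2$. By regularity, the clusters satisfy the hypotheses of Lemma 5.1.

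The clusters change at most $CRT$ times as $r$ varies. Apply Lemma 5.1 between successive changes. At levels with $\max_{\mathbb Z}(h+g)\le r+R/2$, this gives
$$\psi(r;h,g)=\sum_I\psi(r;h|_I,g|_I)\prod_{I'\ne I}\mathbf P\big(h|_{I'}L_1g|_{I'}\le r\mid h,g\big),$$
up to an error whose integral in $r$ is $O(T^{-10})$. The sum and product run over clusters. By (L2), the product equals $\mathbf P(h'+g\le r\text{ off }I\mid h,g)$ up to a negligible error. By Lemma 5.2, with margin $3R$, these clusters have length at most $\ell/2$ with high probability. At all other levels, $|\psi|$ has integral $O(T^{-10})$, by Lemma 5.1 with margin $R/4$.

For $x\in\mathbb Z$, define
$$W_x(r)=|I\cap\mathbb Z|^{-1}\,\psi(r;h|_I,g|_I)\,\mathbf 1\{h'+g\le r\text{ on }[x-\ell,x+\ell]\setminus I\}$$
if all of the following hold, and set $W_x(r)=0$ otherwise:

- $x$ lies in a cluster $I$ of length at most $\ell/2$;
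- $h+g\le r+R/2$ on $I\cap\mathbb Z$;
- $h$, $g$ and $h'$ oscillate by at most $\ell^2$ on $[x-\ell,x+\ell]$, and $|h'(x)-h(x)|\le\ell$.

Then $W_x$ depends only on the profiles in $[x-\ell,x+\ell]$, and $\int|W_x|\,dr\lesssim1$ deterministically. Let $N_x(r)=\{h'+g\le r\text{ off }[x-\ell,x+\ell]\}$. We have shown that
$$\int\Big|\mathbf E\psi(r;h,g)-\sum_{|x|\le RT}\mathbf E\big[W_x(r)\mathbf 1_{N_x(r)}\big]\Big|\,dr\le CT^{-5}.\tag{6.3}$$

**Step 2: the three conditions.** Give $h'$ the measure $\mu$, and let $g$ be an independent Brownian motion. Following (L3), define
$$h(y)=-\sup_{|z|\le2\ell}\big(-h'(z)+L_1(z,y)\big).$$
Let $\bar W(h',g)$ be the mean of $W_0(0)$ over $L$, multiplied by the indicator that $h'+g\le0$ on $\{\ell\le|y|\le2\ell\}$ and that $h'$ and $g$ oscillate by at most $\ell^2$ on $[-2\ell,2\ell]$.

Let $\nu$ be the image of the signed measure $\bar W\,d\mu\,d\mathbf P$ under the map to
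$$u_\pm=-(h'+g)(\pm2\ell),\qquad w=(h'-g)(2\ell)-(h'-g)(-2\ell).$$
Its total variation is $\lesssim1$, and it is supported where $0\le u_\pm\le C\ell^2$ and $|w|\le C\ell^2$. It depends linearly on $D$, and does not depend on the test or on the slab.

We impose
$$\int u_-u_+\,d\nu=\int u_-u_+w^2\,d\nu=\int u_-^3u_+\,d\nu=0.\tag{6.4}$$
By reflection symmetry, $\nu$ is invariant under $(u_-,u_+,w)\mapsto(u_+,u_-,-w)$. So the integrals of $u_-u_+w$ and $u_-u_+^3$ vanish too. Thus $\nu$ annihilates every polynomial of degree at most four that is odd in each of $u_-$ and $u_+$.

**Step 3: cancellation for Brownian bridges.** Let $\ell^5\le\rho\le\rho_0$. Suppose that $h$ and $g$ are given outside $(x-\rho,x+\rho)$, where they satisfy the regularity bounds, and are independent Brownian bridges inside. We claim that, up to a negligible error,
$$\int\big|\mathbf E[W_x(r)\mathbf 1_{N_x(r)}]\big|\,dr\lesssim\rho^{-5/2}\,\mathbf 1\Big\{(h+g)(x+\rho)\ge\sup_{|y-x|\ge\rho}(h+g)(y)-R\sqrt\rho\Big\}.\tag{6.5}$$
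Only levels within $C\sqrt\rho\log T$ of $(h+g)(x+\rho)$ contribute, and $N_x(r)$ forces $h+g\le r+R$ outside the interval. So it suffices to bound the integrand by $\rho^{-3}$, in the sense of $\lesssim$. Take $x=r=0$.

Outside a negligible event, $h+g$ oscillates by more than $3R$ on each of $\pm[\rho/2,3\rho/4]$. Let $z_\pm$ be the first integers in these intervals with $|(h+g)(z_\pm)|\ge R$. Within distance $3R$ of $z_\pm$, the sign of $h'+g$ is determined by $h+g$. By (L2), the part of $N_0$ outside $[z_-,z_+]$ is conditionally independent of the rest, given $h$ and $g$. We replace its indicator by its conditional probability, which depends only on $h$ and $g$ in $\{|y|\ge\rho/3\}$.

Average over $h$ outside $[-0.9\rho,0.9\rho]$. On that interval, the law of $h$ has a density with respect to $\mu$ that depends only on the two endpoint values. This density is at most $e^{C\log^2T}$, so the exceptional events in (L1) and (L2) remain negligible.

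Now apply (L3), and generate $h$ from $h'$ by an independent landscape. By (L2), the values of $h$ on $[-\ell,\ell]$ and on $\{|y|\ge\rho/3\}$ use independent copies of that landscape. The latter values depend on $h'$ only in $\{|y|\ge\rho/4\}$. The expectation is therefore an average, against a positive measure of mass at most $1+o(1)$, of
$$\mathbf E\big[\bar W(h',g)\,\mathbf 1\{h'+g\le0\text{ on }2\ell\le|y|\le\rho/4\}\big],\tag{6.6}$$
where $h'$ and $g$ are independent bridges on $[-\rho/4,\rho/4]$.

The processes $-(h'+g)$ and $h'-g$ are independent bridges of variance 4. Let $U_\pm\ge0$ be the endpoints of the first, and let $V$ be the total increment of the second. We may assume that $|V|\le R\sqrt\rho$. Let $p_s$ be the heat kernel of variance 4, let $p_s^0$ be the same kernel killed at zero, and put $s=\rho/4-2\ell$. Then (6.6) equals
$$\int\frac{p^0_s(U_-,u_-)\,p^0_s(u_+,U_+)}{p_{\rho/2}(U_+-U_-)}\cdot\frac{p_{2s}(V-w)}{p_{\rho/2}(V)}\,d\nu .$$
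The integrand is $\rho^{-1/2}$ times a smooth function of $(u_-,u_+,w)/\sqrt\rho$ that is odd in $u_-$ and in $u_+$. Since $(U_+-U_-)^2\le U_+^2+U_-^2$, its derivatives of order five are at most $R^C$ on the relevant range. Taylor's formula and (6.4) show that the integral is $\lesssim\rho^{-1/2}\rho^{-5/2}$. This proves (6.5).

**Step 4: resampling.** Fix $x$. Split according to which support points of $f_0$ and $g_0$ attain $h(x)$ and $g(x)$, breaking ties by their order. Let $\mathcal E$ be one of these finitely many events.

Let $\mathcal A$ and $\tilde{\mathcal A}$ be the ensembles attached to these two points, shifted by the values of $f_0$ and $g_0$ there. Let $b^+$ and $b^-$ be the barriers in (4.1) and in its mirror version, produced by the points of $\operatorname{supp}f_0$ to the right and to the left. We take the starting points $a$ outside the window.

Call a scale $\rho=2^{-i}\rho_0\ge\ell^5$ *clear* if
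$$\min_\pm\mathcal A_1(x\pm\rho)\ge\max_{[x-\rho,x+\rho]}(\mathcal A_2\vee b^+\vee b^-)+R\sqrt\rho,$$
and the same holds for $\tilde{\mathcal A}$.

The event that $\rho$ is the largest clear scale does not depend on the two top lines inside $(x-\rho,x+\rho)$. On this event, up to a negligible error, those lines are conditionally free bridges that stay above all barriers. By (4.1), the event $\mathcal E$ and the values of $h$ and $g$ outside the interval then do not depend on these bridges. On $\mathcal E$, the profiles $h$ and $g$ equal the bridges inside the interval. So (6.5) applies. If no scale is clear, we use $\int|W_x|\,dr\lesssim1$, which is comparable to (6.5) at the smallest scale.

Let $\mathcal B_{x,\rho}$ be the event that $\mathcal E$ holds, that $2\rho$ is not clear, and that $(h+g)(x)\ge\sup(h+g)-2R\sqrt\rho$. The contribution of $\mathcal E$ to the sum in (6.3), integrated in $r$, is
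$$\lesssim\ \sum_{|x|\le RT}\Big(\rho_0^{-5/2}+\sum_{\rho<\rho_0}\rho^{-5/2}\,\mathbf P(\mathcal B_{x,\rho})\Big).\tag{6.7}$$

**Step 5: barriers are rarely close to a maximizer.** We show that, for every interval $J$ of length $\rho_0$ in the window,
$$\sum_{x\in J}\mathbf P(\mathcal B_{x,\rho})\le R^C\rho\,(\rho/\rho_0)^{5/4}.\tag{6.8}$$
We may assume that $\rho\le\rho_0/R^{10}$ and that $J=[\rho_0,2\rho_0]$. By symmetry, suppose that clearness fails because of $b=b^+$ or $b=\mathcal A_2$. In both cases, $b-\mathcal A_2$ is nondecreasing and $b\le h$. On $\mathcal E$, we also have $b\le\mathcal A_1$ to the left of $x$.

Put $e=R^2\sqrt\rho$, and let $z$ be the first point of $\rho\mathbb Z$ beyond $x+2\rho$. By regularity, $\mathcal B_{x,\rho}$ implies the following three statements.

1. $b-\mathcal A_1\le e$ on $[0,z]$, and $(b-\mathcal A_1)(z)\ge-e$.
2. On $[0,3\rho_0]$, the sum $\mathcal A_1+\tilde{\mathcal A}_1$ exceeds its value at $z$ by at most $e$.
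3. On $[z,3\rho_0]$, the sum $\mathcal A_2+\tilde{\mathcal A}_1$ exceeds its value at $z$ by at most $2e$.

The third holds because $b+\tilde{\mathcal A}_1\le h+g$ and the increments of $b$ dominate those of $\mathcal A_2$.

By (L5), at the cost of a constant factor and a negligible error, we may take the increments of $\mathcal A_1,\mathcal A_2,\tilde{\mathcal A}_1$ on $[0,3\rho_0]$ to be independent Brownian motions, given the past and the lower lines. Indeed, the free bridges have length at least $T\tau^{2/3}\gg\rho_0$ and slopes $O(R/(\tau\sqrt T))$. So their densities on this interval are bounded when the regularity bounds hold.

To the right of $z$, statements 2 and 3 require two Brownian motions with correlation $\frac12$ to stay below $2e$. This is survival in a planar cone of angle $2\pi/3$, which has probability at most $C(e^2/\rho_0)^{3/4}$ [Sp].

To the left of $z$, put
$$Y=\tfrac12(\mathcal A_1+\tilde{\mathcal A}_1),\qquad S=b-\tfrac12(\mathcal A_1-\tilde{\mathcal A}_1).$$
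These processes are independent, and $b-\mathcal A_1=S-Y$. Statements 1 and 2 give
$$|Y(z)-S(z)|\le e,\qquad Y(z)\ge\max_{[0,z]}Y-e,\qquad S(z)\ge\max_{[0,z]}S-3e.$$
Given $S$, the first two conditions have probability at most $Ce^2/\rho_0$, by the reflection principle. We may also assume that $|S(z)-Y(0)|\le R\sqrt{\rho_0}$.

The increments of $S$ dominate those of a Brownian motion. So whenever the third condition holds, the running maximum of $S$ rises by $e$ within the next distance $e^2$, with conditional probability at least $c$. The expected number of such $z\in\rho\mathbb Z$ in the allowed range of heights is therefore at most $C(e^2/\rho)R\sqrt{\rho_0}/e$.

Multiply these three bounds. Each $z$ accounts for $O(\rho)$ values of $x$, so (6.8) follows.

By (6.8), the expression (6.7) is
$$\lesssim T\rho_0^{-5/2}+(T/\rho_0)\rho_0^{-5/4}\le2T^{-1.22}.$$
Together with (6.3), this proves (6.2). ∎

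### 6.3 Adjusting the parameters

*Proof of Proposition 1.6.* Let $\iota=(0,1,1)$, and let $\Delta^\pi$ compare $L^\pi$ with $L$. We first show that, for $\pi$ near $\iota$,
$$\|\Delta^\pi\|_t\le C|\pi-\iota|_t.\tag{6.9}$$
The drift contributes at most $|c|t^{2/3}$, so take $c=0$. By scaling, $\lambda(\pi)=\|\Delta^\pi\|_t$ does not depend on $t$. By (L1) and continuity, it tends to zero as $\pi\to\iota$. The flow $L^\pi$ is $(n,\lambda(\pi))$-admissible for all large $n$.

Suppose that $\lambda(\pi)/|\pi-\iota|_1\to\infty$ along a sequence. Lemma 6.1 then gives a limit of $\Delta^\pi/\lambda(\pi)$ with norm one. By (L6), this limit vanishes when $f$ and $g$ have finite support and $F'$ has compact support. Such tests are dense, which is a contradiction. This proves (6.9). By scaling, it also proves the last assertion of the proposition.

Lemma 6.1 and (L6) now show that, for each $\mathbf u\in\mathbb R^3$, the quotient $\Delta^{\iota+s\mathbf u}/s$ converges as $s\downarrow0$ to some $D^{\mathbf u}\in\mathcal D$. This limit is linear in $\mathbf u$.

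The map $\mathbf u\mapsto D^{\mathbf u}$ is injective. Indeed, $L_1^\pi(0,y)$ has the law of $c-\alpha y^2/\beta+\alpha\beta^{1/3}\mathrm{TW}$, and the functions $c$, $\alpha/\beta$ and $\alpha\beta^{1/3}$ have independent differentials at $\iota$. By Proposition 6.2, every element of $\mathcal D$ therefore has the form $D^{\mathbf u}$.

Suppose that the proposition fails along a sequence with $\lambda_*\to0$. Rescale by $n$, subtract the drift, and dilate space and height so that $L^\pi$ becomes $L$. The dilation changes all distances by a factor $1+o(1)$. By Lemma 6.1, $\Delta/\lambda$ converges along a subsequence to some $D^{\mathbf u}$. Hence, for every $t_0>0$,
$$\sup_{t_0\le t\le2}\operatorname{dist}_t(K,L^{\iota+\lambda\mathbf u})=o(\lambda).$$
For $1/n\le t\le t_0$, admissibility and (6.9) give
$$\operatorname{dist}_t(K,L^{\iota+\lambda\mathbf u})\le\lambda\big((1+o(1))t^{-\kappa}+C|\mathbf u|\big).$$
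If $t_0$ is small, both bounds are eventually below $2^{\kappa/4}\lambda t^{-\kappa}$. Undoing the dilation gives $\pi'$ with $|\pi'-\pi|_n=O(\lambda)$ and $e_{2n}(\pi')\le2^{-\kappa/2}\lambda$. This contradicts the choice of the sequence. ∎

## 7 Remarks on other densities and asymmetries

Because the proof uses compactness, it gives no explicit value of $q_0(j)$. The restriction to density $j$ enters twice. It is the setting of [CST], and it provides the reflection symmetry that reduces the five moments of $\nu$ to the three in (6.4).

**Question 1.** Does Theorem 1.2 hold at every density in $(0,2j)$, in a frame moving with the characteristic?

We used that $q$ is near $1$ to bring the model close to the directed landscape at one scale.

**Question 2.** Can one take $q_0(j)=0$?

## References

- [ACH1] A. Aggarwal, I. Corwin, M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.
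- [ACH2] A. Aggarwal, I. Corwin, M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.
- [AL] M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40 (1987).
- [BB] A. Borodin, A. Bufetov. Color-position symmetry in interacting particle systems. *Ann. Probab.* 49 (2021).
- [BKS] M. Balázs, J. Komjáthy, T. Seppäläinen. Microscopic concavity and fluctuation bounds in a class of deposition processes. *Ann. Inst. H. Poincaré Probab. Statist.* 48 (2012).
- [BS] M. Balázs, T. Seppäläinen. Fluctuation bounds for the asymmetric simple exclusion process. *ALEA* 6 (2009).
- [Bu] A. Bufetov. Interacting particle systems and random walks on Hecke algebras. arXiv:2003.02730.
- [CG1] I. Corwin, P. Ghosal. Lower tail of the KPZ equation. *Duke Math. J.* 169 (2020).
- [CG2] I. Corwin, P. Ghosal. KPZ equation tails for general initial data. *Electron. J. Probab.* 25 (2020).
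- [CGRS] G. Carinci, C. Giardinà, F. Redig, T. Sasamoto. A generalized asymmetric exclusion process with $U_q(\mathfrak{sl}_2)$ stochastic duality. *Probab. Theory Related Fields* 166 (2016).
- [CH] I. Corwin, A. Hammond. Brownian Gibbs property for Airy line ensembles. *Invent. Math.* 195 (2014).
- [CST] I. Corwin, H. Shen, L.-C. Tsai. ASEP($q,j$) converges to the KPZ equation. arXiv:1602.01908.
- [Da] D. Dauvergne. Wiener densities for the Airy line ensemble. arXiv:2302.00097.
- [DOV] D. Dauvergne, J. Ortmann, B. Virág. The directed landscape. *Acta Math.* 229 (2022).
- [DV] D. Dauvergne, B. Virág. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
- [DZ] D. Dauvergne, L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
- [HP] Z. Himwich, S. Parekh. The directed landscape is a black noise. arXiv:2404.16801.
- [Ku] J. Kuan. Stochastic fusion of interacting particle systems and duality functions. arXiv:1908.02359.
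- [LNS] B. Landon, C. Noack, P. Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. *Ann. Probab.* 51 (2023).
- [MQR] K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. *Acta Math.* 227 (2021).
- [Mu] C. Mueller. On the support of solutions to the heat equation with noise. *Stochastics Stochastics Rep.* 37 (1991).
- [QR] J. Quastel, D. Remenik. KP governs random growth off a 1-dimensional substrate. *Forum Math. Pi* 10 (2022).
- [QS] J. Quastel, S. Sarkar. Convergence of exclusion processes and KPZ equation to the KPZ fixed point. arXiv:2008.06584.
- [Ran] J. Ransford. Universality of directed polymers in the intermediate disorder regime. Preprint (2023).
- [Sp] F. Spitzer. Some theorems concerning 2-dimensional Brownian motion. *Trans. Amer. Math. Soc.* 87 (1958).
- [SV] S. Sarkar, B. Virág. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. *Ann. Probab.* 49 (2021).
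- [TW] C. Tracy, H. Widom. Asymptotics in ASEP with step initial condition. *Comm. Math. Phys.* 290 (2009).
- [Vir] B. Virág. The heat and the landscape I. arXiv:2008.07241.
- [Wa] J. Warren. Dyson's Brownian motions, intertwining and interlacing. *Electron. J. Probab.* 12 (2007).
- [Wu] X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
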